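\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ch}{\mathcal{Z}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\idim}{\overline{\mathrm{idim}}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}

\title{Mean dimension of the space of complex subvarieties}
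\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dynamical system of $n$-dimensional complex subvarieties of $\C^N$ whose volume in
every unit ball is at most $d$. Gromov introduced it in 1999 and proved an upper bound on its mean
dimension which is far from the expected order $d^{n+1}$. We prove that the order is $d^{n+1}$ for
all $n<N$. For hypersurfaces we also determine the leading constant. The proof passes from mean
dimension to an invariant measure by the method of Lindenstrauss and Tsukamoto. The information
carried by this measure is then estimated by $L^2$ methods, real algebraic geometry and the ergodic
theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result}

This paper measures the size of a dynamical system whose points are complex subvarieties.
We give the definitions and the result first. The history is in \S\ref{sub: backgrounds}.

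Fix integers $0\leq n<N$. For $d>0$ let $\M_d$ be the set of closed complex analytic subsets
$X\subset\C^N$ of pure dimension $n$, the empty set included, which satisfy
\[ \vol\left(X\cap B(a,1)\right)\leq d \quad (\forall a\in\C^N). \]
Here $\vol$ is the $2n$-dimensional volume and $B(a,r)$ is the open Euclidean ball.
With the topology of local Hausdorff convergence $\M_d$ is compact, and $\C^N$ acts on it by
translations. The \textbf{mean dimension} $\mdim(\M_d)$ of this action is, informally, the number of
real parameters of a subvariety per unit volume of $\C^N$. It is defined in \S\ref{sub: mean dimension}.

\begin{theorem}[\textbf{Main Theorem}] \label{main theorem}
\leavevmode
\begin{enumerate}
 \item There are positive constants $c, C, d_0$ depending only on $N$ such that
 \[ c\, d^{\,n+1}\leq \mdim(\M_d)\leq C\, d^{\,n+1} \quad (d\geq d_0). \]
 \item If $n=N-1$, then for every $d>0$
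 \[ \mdim(\M_d)\leq 2\left(\frac{(N-1)!\,d}{\pi^N}\right)^N, \]
 and the ratio of the two sides tends to $1$ as $d\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
 \item For curves in $\C^2$ the theorem gives $\mdim(\M_d)\sim 2d^2/\pi^4$.
 \item The members of $\M_d$ may be reducible and may have arbitrary singularities.
 \item The lower bound in (1) is essentially due to Gromov \cite{Gromov}. The new statements are the
 upper bound in (1) and the whole of (2).
\end{enumerate}
\end{remark}

\subsection{Backgrounds} \label{sub: backgrounds}

Gromov \cite{Gromov} introduced mean dimension in order to count solutions of elliptic problems on
non-compact manifolds. Two of his main examples were holomorphic maps with bounded derivative and
complex subvarieties with bounded local volume. For maps $\C\to\C P^N$ (Brody curves) the mean
dimension was computed by Matsuo--Tsukamoto \cite{MT} and Tsukamoto \cite{Tsu18}.

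Much less has been known about subvarieties. A hypersurface of degree $d$ in a polarized
$(n+1)$-dimensional complex torus moves in a family of dimension about $d^{\,n+1}$. This is the source
of the expected order of $\mdim(\M_d)$. Gromov \cite[Chapter 4]{Gromov} proved an upper bound by
\textit{sampling}, that is, by embedding the system in a shift. His estimate is much larger than the
expected one, and he left the gap open \cite[pp.~408--409]{Gromov}.

\begin{problem}[Gromov] \label{problem: Gromov}
Find the growth of $\mdim(\M_d)$ in $d$. Is it of order $d^{\,n+1}$?
\end{problem}

Tsukamoto \cite[\S 1]{Tsu18} pointed to this problem as one for which sampling seems inadequate.
We know of no later improvement of Gromov's estimate in the literature.
Theorem \ref{main theorem} solves Problem \ref{problem: Gromov}.

A natural alternative to sampling is to count subvarieties up to a small error, as in the theory of
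metric mean dimension \cite{LW}. This runs into the following difficulty.

\begin{example} \label{example: Holder}
The equations $z_1^k=0$ and $z_1^k=t$ differ by $|t|$, but their zero sets are $|t|^{1/k}$ apart.
In $\M_d$ the number $k$ can be comparable to $d$. So, to know a subvariety within $\varepsilon$, we may
need its equations within $\varepsilon^{k}$. Rounding off the equations therefore wastes a factor $d$
in the exponent.
\end{example}

Our starting point is the main idea of Lindenstrauss--Tsukamoto \cite{LT}. They showed that large mean
dimension produces measures obeying a Frostman scaling law, and that these can be averaged into a
\textit{single} invariant measure which carries much information at \textit{every} resolution.
An upper bound on mean dimension thus reduces to a statement about one random subvariety.
Tsukamoto \cite{Tsu24} used this point of view for Brody curves and proved a ``Ruelle inequality''
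for them. Theorems \ref{theorem: general bound} and \ref{theorem: hypersurface bound} below are
inequalities of this type.

\subsection{Outline of the proof of Theorem \ref{main theorem}}

To a random subvariety $\mu$, invariant under $\Z^{2N}$, we attach two numbers. One is the
\textit{information dimension rate} $\idim(\mu)$. The other is the \textit{mean volume} $v(\mu)$,
which is at most $N!\,d/\pi^N$. The proof has four steps.

\medskip
\textbf{Step 1 (From mean dimension to a measure):}
\[ \mdim(\M_d)\leq \sup_{\mu \text{ ergodic}} \idim(\mu). \]

\textbf{Step 2 (A bound in every codimension):}
\[ \idim(\mu)\leq C\,d^{\,n}\,v(\mu). \]

\textbf{Step 3 (A sharp bound in codimension one):} \textit{If $n=N-1$ and $\mu$ is ergodic, then}
\[ \idim(\mu)\leq 2\left(v(\mu)/N\right)^N. \]

\textbf{Step 4 (Lower bound):} \textit{Perturbations of a theta divisor show that these bounds have
the right order, and the right constant when $n=N-1$.}

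\medskip
Step 1 adapts \cite{LT} to our setting. We prove it in full but claim no novelty for it. See also
\cite{GPW} for a variational principle stated with information dimensions. Step 4 refines Gromov's
construction. The main work is in Steps 2 and 3.

\medskip
\textbf{About Step 2:}
We look at $X$ in a ball of radius $R$ with accuracy $\varepsilon=e^{-R}$. By a method of Skoda
\cite{Skoda}, $X$ is cut out there, up to a tiny error, by polynomials of degree $O(dR^2)$. The mean
value inequality on $X$ shows that such polynomials are controlled on $X$ by their values at
$O(d^{\,n+1}R^{2N})$ points of $X$. From these points we recover $X$, within $\varepsilon$, as a sublevel set
of an explicit rational function. We never round off the points. Instead we count the possible
sublevel sets by real algebraic geometry. That count depends on the number of parameters and not on
the modulus of continuity, so the loss in Example \ref{example: Holder} does not occur.

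\medskip
\textbf{About Step 3:}
The count in Step 2 is uniform over $\M_d$, and the measure only serves to refine it. In Step 3 the
measure is the essential tool. By the ergodic theorem a typical hypersurface has an equation $F$ with
$\log|F|^2$ close to one fixed Hermitian form $\Theta$ on large balls. The number of relevant Taylor
coefficients of $F$ per unit volume is then $\det\Theta/\pi^N$. We have no control on the speed in the
ergodic theorem. So we need the measure to be chosen before the resolution, and this is exactly what
the method of \cite{LT} provides.

\subsection{Open problems and future directions}

We treat only the flat space $\C^N$, and only the Hausdorff topology. Our proof does not cover the
following questions.

\begin{problem}
Does the bound $O(d^{\,n+1})$ hold in every Hermitian manifold with a cocompact amenable group of
holomorphic isometries? Does it hold for subvarieties with multiplicities, in the topology of currents?
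\end{problem}

\begin{problem}
Does $\mdim(\M_d)/d^{\,n+1}$ converge when $1\leq n\leq N-2$?
\end{problem}

\subsection{Organization of the paper and how to read it}

\S\ref{section: preliminaries} collects standard facts. \S\ref{section: idim} carries out Step 1 and
deduces Theorem \ref{main theorem} from the other steps. Steps 2, 3 and 4 occupy
\S\ref{section: general}, \S\ref{section: hypersurface} and \S\ref{section: example} respectively.
A reader who only wants the order of growth can omit \S\ref{section: hypersurface}.
\S\ref{section: example} needs only \S\ref{section: preliminaries}.

\section{Preliminaries} \label{section: preliminaries}

Logarithms are natural. The letter $C$ denotes positive constants depending only on $N$.
We write $b_k=\pi^k/k!$ for the volume of the unit ball of $\C^k$. We identify $\C^N$ with $\R^{2N}$,
and $|z|_\infty$ is the maximum of the absolute values of the real coordinates.
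The symbol $\dist$ always means Euclidean distance.

\subsection{Mean dimension} \label{sub: mean dimension}

For a closed set $X\subset\C^N$ put
\[ \delta_X(z)=\min\Bigl(1,\ \inf_{x\in X}|z-x|_\infty\Bigr). \]
Local Hausdorff convergence means locally uniform convergence of the functions $\delta_X$.
The action is $T^aX=X-a$, so $\delta_{T^aX}(z)=\delta_X(z+a)$. For $A\subset\C^N$ define a
pseudometric
\[ \mathbf{d}_A(X,Y)=\sup_{z\in A}|\delta_X(z)-\delta_Y(z)|. \]

A continuous map is an \textbf{$\varepsilon$-embedding} if its fibers have diameter less than
$\varepsilon$. The \textbf{width dimension} $\widim_\varepsilon$ of a compact space with a continuous
pseudometric is the least dimension of a finite simplicial complex receiving an $\varepsilon$-embedding
from it. We have
\[ \mdim(\M_d)=\lim_{\varepsilon\to0}\lim_{L\to\infty}
   \frac{\widim_\varepsilon\left(\M_d,\mathbf{d}_{[0,L]^{2N}}\right)}{L^{2N}}. \]
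This agrees with the usual definition by a compatible metric \cite{Gromov, LW}, because the
pseudometrics $\mathbf{d}_A$ with $A$ bounded generate the topology.
We will use Gromov's lemma \cite[\S 1.1.2]{Gromov}: if $B$ is the closed ball of radius $r$ in a finite
dimensional real normed space $V$, then
\begin{equation} \label{eq: widim of ball}
  \widim_\varepsilon(B)=\dim V \quad (0<\varepsilon<r).
\end{equation}

\subsection{Entropy}

Let $G=\Z^{2N}$ act continuously on a compact metric space with an invariant probability measure $\mu$.
For a finite Borel partition $\xi$ and a finite set $E\subset G$ put $\xi^E=\bigvee_{a\in E}T^{-a}\xi$.
Let $E_m=\{0,\dots,m-1\}^{2N}$. The \textbf{entropy rate} is
$h_\mu(\xi)=\lim_m H_\mu(\xi^{E_m})/m^{2N}$. It is the integral of the entropy rates of $\xi$ over
the ergodic components of $\mu$. It also satisfies the infimum rule \cite{DFR}:
\begin{equation} \label{eq: infimum rule}
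  h_\mu(\xi)\leq H_\mu(\xi^E)/|E| \quad \text{for every finite nonempty } E\subset G.
\end{equation}
Finally, if $\zeta$ is a finite Borel partition and each $A\in\zeta$ meets $k(A)$ atoms of $\xi^E$, then
\begin{equation} \label{eq: two stage}
  H_\mu(\xi^E)\leq\log|\zeta|+\sum_{A\in\zeta}\mu(A)\log k(A).
\end{equation}

\subsection{Complex subvarieties} \label{sub: subvarieties}

The following facts are standard \cite{Chirka, Demailly}. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$,
$\beta=dd^c|\zeta|^2$ and $\alpha=dd^c\log|\zeta|^2$. For an analytic set $X$ of pure dimension $n$, the
ratio
\[ \nu(z,r)=\frac{\vol(X\cap B(z,r))}{b_nr^{2n}} \]
is nondecreasing in $r$. It is at least $1$ if $z\in X$. If $z\notin X$, then Lelong's formula says
\begin{equation} \label{eq: Lelong}
  \nu(z,r)=\int_{y\in X\cap B(z,r)}\alpha(y-z)^n.
\end{equation}
For $x\in X$ and an entire function $h$ we have the mean value inequality (see \cite[\S 17]{Simon})
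\begin{equation} \label{eq: mean value}
  |h(x)|^2\leq\frac{1}{b_nr^{2n}}\int_{X\cap B(x,r)}|h|^2\,d\vol.
\end{equation}

Volume is not continuous on $\M_d$, so we put our measures on a larger space. Let $\Ch_d$ be the set of
effective holomorphic $n$-chains $Z$ (locally finite sums of irreducible subvarieties with positive
integer multiplicities) whose volume measure $\sigma_Z$, counted with multiplicity, gives mass at most
$d$ to every open unit ball. By Bishop's theorem $\Ch_d$ is compact and metrizable in the topology of
currents, and taking the support is a continuous equivariant surjection $\Ch_d\to\M_d$
\cite[\S\S 15--16]{Chirka}. We write $\delta_Z$ for the function attached to the support of $Z$.

\section{Information dimension rate and the proof of the main theorem} \label{section: idim}

\subsection{Definition of information dimension rate}

For a positive integer $K$ let $P_K=K^{-1}\Z^{2N}\cap[0,1)^{2N}$. For $0<\varepsilon<1$ let
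$\xi_{K,\varepsilon}$ be the partition of $\Ch_d$ according to the values of the integers
$\lfloor\delta_Z(p)/\varepsilon\rfloor$, $p\in P_K$. Then $\xi_{K,\varepsilon}^E$ records the same integers
for $p\in E+P_K$.

\begin{definition}
For a $G$-invariant Borel probability measure $\mu$ on $\Ch_d$, the
\textbf{information dimension rate} and the \textbf{mean volume} are
\[ \idim(\mu)=\sup_K\,\limsup_{\varepsilon\to0}\frac{h_\mu(\xi_{K,\varepsilon})}{\log(1/\varepsilon)},
   \qquad v(\mu)=\int\sigma_Z\left([0,1)^{2N}\right)d\mu(Z). \]
\end{definition}

The first notion is taken from Geiger--Koch \cite{GK}. It plays the role that rate distortion dimension
plays in \cite{LT}. Integrating $\sigma_Z(B(a,1))\leq d$ over $a\in[0,1)^{2N}$ and over $\mu$ gives
\begin{equation} \label{eq: mean volume}
  v(\mu)\leq d/b_N.
\end{equation}

\subsection{Comparison theorems}

The four steps of the proof are the next four theorems.

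\begin{theorem}[Existence of rich measures] \label{theorem: rich measures}
If $0<s<\mdim(\M_d)$, then there is an ergodic measure $\mu$ on $\Ch_d$ with $\idim(\mu)\geq s$.
\end{theorem}

\begin{theorem}[Bound in every codimension] \label{theorem: general bound}
Let $d\geq1$. Every invariant probability measure $\mu$ on $\Ch_d$ satisfies
$\idim(\mu)\leq C\,d^{\,n}\,v(\mu)$.
\end{theorem}

\begin{theorem}[Bound in codimension one] \label{theorem: hypersurface bound}
Let $n=N-1$. Every ergodic measure $\mu$ on $\Ch_d$ satisfies $\idim(\mu)\leq 2(v(\mu)/N)^N$.
\end{theorem}

\begin{theorem}[Lower bound] \label{theorem: lower bound}
Put $q=n+1$. As $d\to\infty$,
\[ \mdim(\M_d)\geq(2-o(1))\,9^{\,q-N}\left(\frac{d}{q\,b_q}\right)^q. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Theorems \ref{theorem: rich measures} and \ref{theorem: general bound} with (\ref{eq: mean volume})
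give $\mdim(\M_d)\leq Cd^{\,n+1}$ for $d\geq 1$. If $n=N-1$, Theorem \ref{theorem: hypersurface bound}
gives $\mdim(\M_d)\leq 2(d/(Nb_N))^N$, and $Nb_N=\pi^N/(N-1)!$. The lower bounds in both parts follow
from Theorem \ref{theorem: lower bound}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: rich measures}}

Choose $\varepsilon_0>0$ such that
\[ \widim_{\varepsilon_0}\left(\M_d,\mathbf{d}_{[0,m]^{2N}}\right)\geq k:=\lceil sm^{2N}\rceil \]
for all large integers $m$. Fix $K>3/\varepsilon_0$. Put $J=(Km)^{2N}$ and
\[ y(X)=\left(K\delta_X(p)\right)_{p\in E_m+P_K}\in\R^J. \]
The functions $\delta_X$ are $1$-Lipschitz for $|\cdot|_\infty$. So if $y(X)$ and $y(Y)$ differ by at most
$1$ in each coordinate, then $\mathbf{d}_{[0,m]^{2N}}(X,Y)\leq3/K<\varepsilon_0$.

The first claim is a Frostman lemma. Its proof is the averaging argument of \cite[\S 4]{LW} and
\cite[\S 3.2]{LT}.

\begin{claim} \label{claim: Frostman}
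There is a probability measure $\nu_m$ on $\Ch_d$ with the following property. If
$K\varepsilon\leq1$, and each $\delta_Z(p)$, $p\in E_m+P_K$, varies by at most $\varepsilon$ on a Borel set
$A$, then $\nu_m(A)\leq2^J(K\varepsilon)^k$.
\end{claim}

\begin{proof}
We first show that for each $u\in(\R/\Z)^J$ some $y(X)$ agrees with $u$ modulo $1$ in at least $k$
coordinates. Suppose this fails for some $u$. By compactness there is $0<\eta<1/2$ such that, for every
$X$, fewer than $k$ coordinates $y_p(X)$ lie within $\eta$ of $u_p+\Z$. Choose continuous nondecreasing
functions $f_p:\R\to\R$ with $f_p(t+1)=f_p(t)+1$ which take integer values outside the
$\eta$-neighborhood of $u_p+\Z$. Then $X\mapsto(f_p(y_p(X)))_p$ maps $\M_d$ into a finite part of the
$(k-1)$-skeleton of the unit cubical grid. Since $f_p(t)=f_p(t')$ implies $|t-t'|<1$, this map is an
$\varepsilon_0$-embedding. This contradicts the choice of $\varepsilon_0$.

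There are at most $2^J$ sets of $k$ coordinates. Hence for one of them the projection of
$y(\M_d)$ to the corresponding torus $(\R/\Z)^k$ has Haar measure at least $2^{-J}$. This projection is a
continuous image of $\Ch_d$. So its normalized Haar measure is the push-forward of a probability
measure $\nu_m$ on $\Ch_d$. The set $A$ is mapped into a box with sides $K\varepsilon$, and the claim follows.
\end{proof}

Next we average, using Misiurewicz's argument \cite{Misiurewicz} as in \cite[\S 4.3]{LT}. Let $\mu$ be a
weak$^*$ limit point of
\[ \mu_m=m^{-2N}\sum_{b\in E_m}T^b_*\nu_m. \]
It is $G$-invariant, and it does not depend on any resolution.

Let $0<\varepsilon<1/K$. Let $\xi$ be the partition given by the integers
$\lfloor\delta_Z(p)/\varepsilon+t\rfloor$, $p\in P_K$, where $t\in[0,1)$ is chosen so that the atoms have
$\mu$-null boundaries. Only countably many $t$ are excluded. Claim \ref{claim: Frostman} gives
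\[ H_{\nu_m}(\xi^{E_m})\geq m^{2N}\left(s\log\frac{1}{K\varepsilon}-K^{2N}\log2\right). \]
Fix an integer $R\geq1$. For each $a\in E_R$ the cubes $b+E_R$ with $b\in(a+RG)\cap E_m$ cover all but at
most $2NRm^{2N-1}$ points of $E_m$. We use subadditivity of entropy, sum over $a$, and then use
concavity. As $m\to\infty$ this gives
\begin{align*}
 R^{2N}H_{\nu_m}(\xi^{E_m})&\leq\sum_{b\in E_m}H_{T^b_*\nu_m}(\xi^{E_R})+O(m^{2N-1})\\
 &\leq m^{2N}H_{\mu_m}(\xi^{E_R})+O(m^{2N-1}).
\end{align*}
Divide by $(Rm)^{2N}$, pass to the limit $\mu$, and let $R\to\infty$. Each atom of $\xi_{K,\varepsilon}$
meets at most $2^{K^{2N}}$ atoms of $\xi$. We obtain
\[ h_\mu(\xi_{K,\varepsilon})\geq s\log\frac{1}{K\varepsilon}-2K^{2N}\log2 \quad (0<\varepsilon<1/K). \]

For $\varepsilon\leq1/2$ the ratio $h_{\mu'}(\xi_{K,\varepsilon})/\log(1/\varepsilon)$ is at most $2K^{2N}$ for
every invariant $\mu'$. Apply Fatou's lemma, along $\varepsilon=1/j$, to the ergodic decomposition of $\mu$.
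It yields an ergodic component $\mu'$ with $\idim(\mu')\geq s$. \qed

\section{Proof of Theorem \ref{theorem: general bound}: $L^2$ methods and real algebraic geometry}
\label{section: general}

\subsection{Counting sets which have an algebraic description}

\begin{definition}
Let $Q(y,x)$ be a real polynomial on $\R^\ell\times\R^{2N}$. Let $\Omega\subset\C^N$ and $\varepsilon>0$.
We say that $Q$ \textbf{describes} a closed set $X$ \textbf{on $\Omega$ at resolution $\varepsilon$} if
there is $y\in\R^\ell$ such that
\[ Q(y,x)<0\quad(x\in X\cap\Omega),\qquad Q(y,x)>0\quad(x\in\Omega,\ \dist(x,X)\geq\varepsilon). \]
\end{definition}

For a bounded set $\Omega$ put $E(\Omega)=\{a\in G\mid a+[-1,2]^{2N}\subset\Omega\}$.

The next lemma belongs to the circle of ideas of Vitushkin, Warren \cite{Warren} and Yomdin \cite{YC}.
The perturbation in its proof is a standard device of real algebraic geometry \cite{BPR}.

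\begin{lemma} \label{lemma: counting}
Let $Q$ have degree at most $m$, where $m\geq1$. Let $0<\varepsilon<1$, let $E=E(\Omega)$ be nonempty, and put
$P=E+P_K$. The chains whose supports are described by $Q$ on $\Omega$ at resolution $\varepsilon$ meet at most
\[ 2^{|P|}\left(Cm^{2N+1}|P|/\varepsilon\right)^{\ell+1} \]
atoms of $\xi_{K,\varepsilon}^E$.
\end{lemma}

\begin{proof}
Choose one such chain in each atom that is met. Let $X_1,\dots,X_M$ be the supports and
$y_1,\dots,y_M$ the parameters. For $p\in P$ and an integer $1\leq j\leq1/\varepsilon$, consider the cube
$I_{p,j}=\{|x-p|_\infty\leq j\varepsilon\}\subset\Omega$. Put
\[ g(y,x)=Q(y,x)+\eta\sum_{i=1}^{2N}x_i^{2m},\qquad f_{p,j}(y)=\min_{x\in I_{p,j}}g(y,x). \]
Fix $\eta>0$ small. Then for all $t$ near $0$ and all $y$ near $y_i$,
\begin{equation} \label{eq: answers}
\begin{aligned}
 f_{p,j}(y)&<t &&\text{if } X_i \text{ meets } I_{p,j},\\
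 f_{p,j}(y)&>t &&\text{if } |x-p|_\infty\geq(j+1)\varepsilon \text{ for all } x\in X_i.
\end{aligned}
\end{equation}
Indeed these are finitely many strict inequalities, and they hold for $\eta=t=0$ and $y=y_i$.

\begin{claim}
For each face of $I_{p,j}$ there is a polynomial $\chi(t,y)$, monic in $t$ and of degree at most
$Cm^{2N+1}$ in $y$, such that $\chi(\cdot,y)$ vanishes at every critical value of $g(y,\cdot)$ on the
affine span of the face.
\end{claim}

\begin{proof}
For a vertex $x$ take $\chi=t-g(y,x)$. For another face, let $x$ denote the free variables. At a
critical point we have $x_i^{2m-1}=-\partial_iQ/(2m\eta)$ for each of them. This substitution lowers the
degree in $x$ by at least $m$ and raises the degree in $y$ by at most $m$. Let $x^\gamma$ run over the
monomials with all exponents at most $2m-2$. The polynomial $g\,x^\gamma$ has degree at most $6Nm$ in $x$.
So after at most $6N$ rounds of substitution we get identities
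\[ g(y,x)\,x^\gamma=\sum_{\gamma'}A_{\gamma\gamma'}(y)\,x^{\gamma'}, \]
valid at all critical points, where $\deg A_{\gamma\gamma'}\leq7Nm$. The vector $(x^\gamma)_\gamma$ is nonzero,
since $x^0=1$. Thus $g(y,x)$ is an eigenvalue of the matrix $A(y)$, whose size is at most $(2m)^{2N}$.
Take $\chi(t,y)=\det(t-A(y))$.
\end{proof}

Fix $t$ near $0$ such that none of the polynomials $\chi(t,\cdot)$ vanishes identically. This excludes only
finitely many $t$, because they are monic in $t$. Let $\Pi(y)$ be their product over all $p$, $j$ and faces.
Its degree $k$ is at most $Cm^{2N+1}|P|/\varepsilon$. A minimum over a cube is a critical value on one
of its faces. Hence each continuous function $f_{p,j}-t$ has constant sign on each component of
$\{\Pi\neq0\}$. This set is homeomorphic to $\{(y,u)\in\R^{\ell+1}\mid u\,\Pi(y)=1\}$. By Milnor's
theorem \cite{Milnor} it has at most $(k+1)(2k+1)^\ell$ components.

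Move each $y_i$ slightly into $\{\Pi\neq0\}$, keeping (\ref{eq: answers}). For $p\in P$ let $j(p)$ be the
least $j$ with $f_{p,j}(y_i)<t$. Put $j(p)=\lfloor1/\varepsilon\rfloor+1$ if there is none. The numbers
$j(p)$ depend only on the component containing $y_i$. By (\ref{eq: answers}),
\[ (j(p)-1)\varepsilon\leq\delta_{X_i}(p)<(j(p)+1)\varepsilon. \]
So each component accounts for at most $2^{|P|}$ atoms.
\end{proof}

We always use the lemma with $\varepsilon=e^{-R}$, $|E|=O(R^{2N})$ and $m$ bounded by a power of $R$.
The logarithm of the number of atoms is then at most
\begin{equation} \label{eq: count}
  O(R^{2N})+(\ell+1)\left(R+O(\log R)\right) \quad (R\to\infty).
\end{equation}
The implied constants may depend on $K$ and $d$, but they do not depend on $\ell$.

\subsection{Equations of controlled growth}

In the rest of this section $d\geq1$. The next lemma is a quantitative form of Skoda's construction
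\cite{Skoda}.

\begin{lemma} \label{lemma: equations}
There is $C_0\geq1$, depending only on $N$, with the following property. Let $X\in\M_d$, $R\geq1$,
$|x|\leq R$ and $\dist(x,X)\geq e^{-R}$. Then there is a holomorphic function $F$ on the polydisc
$\{|z_i|<12R\}$ which vanishes on $X$ and satisfies
\[ |F|\leq1,\qquad |F(x)|\geq e^{-C_0dR^2}. \]
\end{lemma}

\begin{proof}
Let $g(\zeta)=\chi(\zeta)\log|\zeta|^2$. Here $0\leq\chi\leq1$ is smooth, equal to $1$ for $|\zeta|\leq1/2$ and
equal to $0$ for $|\zeta|\geq3/4$. For $z\notin X$ define
\[ U(z)=\int_{y\in X}(g\,\alpha^n)(y-z)\leq0. \]
We establish three estimates.

\textbf{(a) Curvature.} The function $U$ is the integral, along the fibers of
$(\C^N\setminus X)\times X\to\C^N\setminus X$, of the pull-back of $g\alpha^n$ by $(z,y)\mapsto y-z$.
The projection is proper on the support of this form, and the current of integration over $X$ is
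closed. So $dd^cU$ is the fiber integral of the pull-back of $dd^cg\wedge\alpha^n$.
For $0<|\zeta|<1/2$ this form is $\alpha^{n+1}\geq0$. For $|\zeta|>3/4$ it is zero. In between we have
$dd^cg\geq-C\beta$ and $0\leq\alpha\leq C\beta$, so it is at least $-C\beta^{n+1}$ in the sense of strong
positivity. The pull-back of $\beta$ is at most $2(\beta_z+\beta_y)$. Therefore
\[ dd^cU\geq-C\,\vol(X\cap B(z,1))\,\beta\geq-C_1d\,\beta \]
outside $X$, where $C_1$ depends only on $N$.

\textbf{(b) Lower bound at $x$.} We have $g(y-x)\geq-2R$ for $y\in X$. So (\ref{eq: Lelong}) gives
$U(x)\geq-2R\,\nu(x,1)\geq-CdR$.

\textbf{(c) Singularity along $X$.} Let $0<t=\dist(z,X)\leq1/4$. For $r\geq2t$ the ball $B(z,r)$
contains a ball of radius $r/2$ centered on $X$, so $\nu(z,r)\geq4^{-n}$. For $|\zeta|\leq1/2$ we have
$g(\zeta)\leq-2\int_{|\zeta|}^{1/2}dr/r$. By (\ref{eq: Lelong}),
\[ U(z)\leq-2\int_0^{1/2}\nu(z,r)\frac{dr}{r}\leq2\cdot4^{-n}\log(4t). \]

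Put $\varphi=4^nN\left(U+C_1d\,|z-x|^2\right)$ outside $X$ and $\varphi=-\infty$ on $X$. By (a) and (c) it is
plurisubharmonic on $\C^N$. By (c), for each $y\in X$ we have $e^{-\varphi}\geq c\,|z-y|^{-2N}$ near $y$ with
some $c>0$. So $e^{-\varphi}$ is not integrable near any point of $X$.

Let $\rho=14NR$.The Ohsawa--Takegoshi theorem \cite{OT}, applied to a point in a ball, gives a holomorphic function $F$
on $B(x,\rho)$ with
\[ |F(x)|^2=e^{\varphi(x)},\qquad \int_{B(x,\rho)}|F|^2e^{-\varphi}\leq C\rho^{2N}. \]
It vanishes on $X$, since the integral is finite. We have $\varphi\leq CdR^2$ on $B(x,\rho)$. So
$|F|\leq e^{CdR^2}$ on $B(x,\rho-1)$, which contains the polydisc. By (b), $|F(x)|\geq e^{-CdR}$.
Dividing $F$ by a constant proves the lemma.
\end{proof}

\subsection{Polynomials on a subvariety}

Put
\[ \lambda=4C_0d,\qquad \theta=e^{-\lambda R^2},\qquad D=\lceil\lambda R^2\rceil,\qquad
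   \Omega=\overline{B(0,R)}. \]
Let $\Pol$ be the Hilbert space of holomorphic polynomials of degree at most $D$ in which the monomials
$(z/3R)^\gamma$ are orthonormal. Its dimension is at most $(D+1)^N$. Let $k_z\in\Pol$ be the vector with
$F(z)=\langle F,k_z\rangle$ for all $F\in\Pol$. Below, ``$R$ is large'' means large in terms of $d$ and
$N$, uniformly in $X$.

The first half of the next proof is the dimension count by the mean value inequality, as in
Li \cite{Li}. The second half is the classical choice of Fekete points.

\begin{lemma} \label{lemma: sampling}
Let $R$ be large and $X\in\M_d$. There are points $s_1,\dots,s_r\in X\cap\Omega$, with
\begin{equation} \label{eq: number of points}
  0\leq r\leq C\,d^{\,n}\,\vol(X\cap B(0,2R)),
\end{equation}
such that
\[ |F(x)|\leq\sum_{i=1}^r|F(s_i)|+(r+1)\,\theta\norm{F} \quad (F\in\Pol,\ x\in X\cap\Omega). \]
\end{lemma}

\begin{proof}
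Apply (\ref{eq: mean value}) to $F(z)e^{-\lambda z\cdot\bar x}$ on a ball of radius $\lambda^{-1/2}\leq 1$.
For $x\in X$ we get
\begin{equation} \label{eq: weighted mean value}
  |F(x)|^2e^{-\lambda|x|^2}\leq C\lambda^n\int_{X\cap B(x,1)}|F|^2e^{-\lambda|z|^2}d\vol.
\end{equation}
For $j=2,3$ consider the Hermitian forms
\[ q_j(F)=\int_{X\cap B(0,jR)}|F|^2e^{-\lambda|z|^2}d\vol \]
on $\Pol$. Choose a basis $F_1,F_2,\dots$ of a complement of the kernel of $q_3$ which is orthonormal for
$q_3$ and orthogonal for $q_2$. The sum $\sum_i|F_i(x)|^2$ is the maximum of $|F(x)|^2$ over the $F$ in
their span with $q_3(F)\leq1$. By (\ref{eq: weighted mean value}) it is at most
$C\lambda^ne^{\lambda|x|^2}$ for $x\in X\cap B(0,2R)$. Integrating, we get
\[ \sum_iq_2(F_i)\leq C\lambda^n\,\vol(X\cap B(0,2R)). \]
Let $\Pol_0$ be spanned by the kernel of $q_3$ and the $F_i$ with $q_2(F_i)\leq1/2$. Its codimension is at
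most twice the right-hand side.

For $F\in\Pol_0$ we have $q_2(F)\leq q_3(F)-q_2(F)$. The difference is an integral over $2R\leq|z|<3R$,
where $|F|^2\leq\dim\Pol\cdot\norm{F}^2$. So (\ref{eq: weighted mean value}) gives, for $x\in X\cap\Omega$,
\[ |F(x)|^2\leq C\lambda^ne^{\lambda R^2}\,\vol(X\cap B(0,3R))\,e^{-4\lambda R^2}\dim\Pol\cdot\norm{F}^2
   \leq\theta^2\norm{F}^2. \]
The last step holds for large $R$, because the volume and $\dim\Pol$ grow polynomially in $R$.
In other words $\norm{k_x-k_x'}\leq\theta$, where $k_x'$ is the orthogonal projection of $k_x$ to
$\Pol_0^\perp$.

Let $r$ be the dimension of the span of the vectors $k_x'$, $x\in X\cap\Omega$. It satisfies
(\ref{eq: number of points}). By compactness we can choose $s_1,\dots,s_r\in X\cap\Omega$ maximizing
$|\det(k'_{s_1},\dots,k'_{s_r})|$ in this span. By Cramer's rule $k_x'=\sum_ic_ik'_{s_i}$ with $|c_i|\leq1$.
Hence $\norm{k_x-\sum_ic_ik_{s_i}}\leq(r+1)\theta$, and the lemma follows.
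\end{proof}

\subsection{Proof of Theorem \ref{theorem: general bound}}

For $S=(s_1,\dots,s_r)\in(\C^N)^r$ define a positive definite operator $A_S$ on $\Pol$ by
\[ \langle A_SF,F\rangle=\theta^2\norm{F}^2+\sum_{i=1}^r|F(s_i)|^2. \]
Put
\[ \mathcal{K}_S(x)=\langle A_S^{-1}k_x,k_x\rangle=\max_{0\neq F\in\Pol}\frac{|F(x)|^2}{\langle A_SF,F\rangle}. \]
This is the reciprocal of a regularized Christoffel function. The use of such functions to detect the
support of a measure is well known \cite{LPP}. By the adjugate formula for $A_S^{-1}$,
\[ Q_r(S,x)=\det A_S\cdot\left(\mathcal{K}_S(x)-\theta^{-1/2}\right) \]
is a real polynomial on $\R^{2Nr}\times\R^{2N}$. Its degree is at most $2D(D+1)^N$, whatever $r$ is.

\begin{claim} \label{claim: description}
Let $R$ be large. Every $X\in\M_d$ is described on $\Omega$ at resolution $e^{-R}$ by $Q_r$, for some $r$
satisfying (\ref{eq: number of points}).
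\end{claim}

\begin{proof}
Take $S$ from Lemma \ref{lemma: sampling}, and note that $r=O(R^{2N})$. If $x\in X\cap\Omega$, then the
Cauchy--Schwarz inequality gives $\mathcal{K}_S(x)\leq r+(r+1)^2<\theta^{-1/2}$.

Now let $x\in\Omega$ and $\dist(x,X)\geq e^{-R}$. Take $F$ from Lemma \ref{lemma: equations}, so that
$|F(x)|\geq\theta^{1/4}$. Let $F^*$ be its Taylor polynomial of degree $D$ at the origin. By Cauchy's
inequality the coefficient of $(z/3R)^\gamma$ is at most $4^{-|\gamma|}$ in absolute value. Hence
$\norm{F^*}\leq2^N$, and on $\Omega$
\[ |F-F^*|\leq\sum_{|\gamma|>D}12^{-|\gamma|}\leq2^N6^{-D}\leq\theta. \]
Since $F(s_i)=0$, we get $\langle A_SF^*,F^*\rangle\leq(4^N+r)\theta^2$. On the other hand
$|F^*(x)|\geq\theta^{1/4}-\theta\geq\theta^{1/2}$. Therefore
\[ \mathcal{K}_S(x)\geq\frac{1}{(4^N+r)\,\theta}>\theta^{-1/2}. \qedhere \]
\end{proof}

Fix $K$. Given a small $\varepsilon$, put $R=\log(1/\varepsilon)$ and $E=E(\Omega)$. Then
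$|E|=(1+o(1))\,b_NR^{2N}$. For $Z\in\Ch_d$ let
\[ \bar r(Z)=\left\lfloor C\,d^{\,n}\sigma_Z(B(0,2R))\right\rfloor, \]
with the constant of (\ref{eq: number of points}). This Borel function takes $O(R^{2N})$ values.
By Claim \ref{claim: description}, the support of a chain with $\bar r(Z)=j$ is described by one of
$Q_0,\dots,Q_j$. Apply (\ref{eq: two stage}) to the level sets of $\bar r$, and use (\ref{eq: count}) with
$\ell\leq2Nj$. We get
\[ H_\mu(\xi_{K,\varepsilon}^E)\leq O(R^{2N})+\left(2N\int\bar r\,d\mu+1\right)\left(R+O(\log R)\right). \]
By invariance, $\int\bar r\,d\mu\leq C\,d^{\,n}\,v(\mu)R^{2N}$. Divide by $|E|\,R$, use
(\ref{eq: infimum rule}), and let $\varepsilon\to0$. This gives
\[ \limsup_{\varepsilon\to0}\frac{h_\mu(\xi_{K,\varepsilon})}{\log(1/\varepsilon)}\leq C\,d^{\,n}\,v(\mu), \]
and $C$ does not depend on $K$. \qed

\section{Proof of Theorem \ref{theorem: hypersurface bound}: Ergodic theorem and Taylor expansion}
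\label{section: hypersurface}

In this section $n=N-1$ and $\mu$ is ergodic.

\subsection{The equation of a typical hypersurface}

Every $Z\in\Ch_d$ is the divisor of an entire function $F_Z$, and $\Delta\log|F_Z|^2=4\pi\sigma_Z$.
Fix a smooth radial probability density $\kappa$ with compact support in the unit ball, and put
$\varphi_Z=\kappa*\log|F_Z|^2$. Let $\Gamma$ be the fundamental solution of the Laplacian. Then
\[ \log|F_Z|^2-\varphi_Z=4\pi\,\sigma_Z*(\Gamma-\Gamma*\kappa). \]
The kernel $\Gamma-\Gamma*\kappa$ is nonpositive and vanishes outside the unit ball. Inside, its absolute
value is at most $C|\zeta|^{2-2N}$, or $C(1+\log(1/|\zeta|))$ if $N=1$. By monotonicity,
$\sigma_Z(B(z,r))\leq d\,r^{2N-2}$ for $r\leq1$. Summing over dyadic shells, we get
\begin{equation} \label{eq: F and phi}
\begin{aligned}
 \log|F_Z|^2&\leq\varphi_Z &&\text{everywhere},\\
 \log|F_Z(z)|^2&\geq\varphi_Z(z)-Cd\,(1+R) &&\text{if } \dist(z,\mathrm{supp}\,Z)\geq e^{-R}.
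\end{aligned}
\end{equation}

The matrix $H(Z)=(\partial_j\bar\partial_k\varphi_Z(0))_{j,k}$ is positive semidefinite. By the
Poincar\'e--Lelong formula it depends only on $Z$, and it is continuous on $\Ch_d$. The complex Hessian
of $\varphi_Z$ at $z$ is $H(T^zZ)$. Put
\[ (\Theta_{jk})=\int\!\!\int_{[0,1]^{2N}}H(T^aZ)\,da\,d\mu(Z),\qquad
   \Theta(z)=\sum_{j,k}\Theta_{jk}z_j\bar z_k. \]
Choose unitary coordinates $w$ in which $\Theta=\sum_i\lambda_i|w_i|^2$. The trace of $H(T^aZ)$ is
$\pi(\kappa*\sigma_Z)(a)$. Hence
\begin{equation} \label{eq: trace}
  \lambda_i\geq0,\qquad \lambda_1+\dots+\lambda_N=\pi\,v(\mu).
\end{equation}
Let $\Omega_R$ be the closed polydisc $\{|w_i|\leq R\}$.

\begin{lemma} \label{lemma: typical equation}
Let $\eta>0$. For $\mu$-almost every $Z$ and all sufficiently large $R$ (depending on $Z$), there is a
holomorphic function $F$ near $\Omega_{2R}$, with divisor $Z$, such that
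\begin{equation} \label{eq: typical equation}
\begin{aligned}
 |F|^2&\leq e^{\Theta+\eta R^2} &&\text{on } \Omega_{2R},\\
 |F(w)|^2&\geq e^{\Theta(w)-2\eta R^2} &&\text{if } w\in\Omega_R,\ \dist(w,\mathrm{supp}\,Z)\geq e^{-R}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi_R(z)=R^{-2}\varphi_Z(Rz)-\Theta(z)$. Its complex Hessian is $H(T^{Rz}Z)-(\Theta_{jk})$, which is
uniformly bounded. Apply the pointwise ergodic theorem for $\Z^{2N}$ \cite[Chapter 6]{Krengel} to
$\int_{[0,1]^{2N}}H(T^aZ)\,da$. For almost every $Z$, the integral of the Hessian of $\psi_R$ tends to
zero over every rational box with a corner at the origin, and hence over every rational box.
For such $Z$ the forms $\omega_R=i\partial\bar\partial\psi_R$ tend to zero weakly.

We work on the ball $B=B(0,4N)$. The radial Poincar\'e lemma gives real $1$-forms $A_R$, bounded
uniformly in $R$, with $dA_R=\omega_R$. Their $(0,1)$-parts are $\bar\partial$-closed. H\"ormander's
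theorem \cite{Hormander} gives functions $u_R$, bounded in $L^2(B)$, with $\bar\partial u_R=A_R^{0,1}$.
Then $v_R=2\,\mathrm{Im}\,u_R$ satisfies $i\partial\bar\partial v_R=\omega_R$. The functions $v_R$ are bounded
in $L^2(B)$ and their Laplacians are uniformly bounded. So they are precompact for locally uniform
convergence on $B$, and every limit as $R\to\infty$ is pluriharmonic. Also $\psi_R-v_R$ is pluriharmonic.
It follows that for all large $R$ there is a pluriharmonic function $h$ on $B$ with
$|\psi_R-h|\leq\eta$ on $\Omega_2$.

Write $R^2h(z/R)=\log|e^{f(z)}|^2$ with $f$ holomorphic on $B(0,4NR)$, and put $F=F_Ze^{-f}$. Then
$\log|F|^2-\Theta$ differs from $\log|F_Z|^2-\varphi_Z$ by at most $\eta R^2$ on $\Omega_{2R}$. The lemma now
follows from (\ref{eq: F and phi}), since $Cd(1+R)\leq\eta R^2$ for large $R$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: hypersurface bound}}

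Fix $0<t<1/2$ and put $\eta=t^2/4$. Let $\mathcal{Y}_R$ be the set of chains $Z\in\Ch_d$ which have an
equation $F$ as in (\ref{eq: typical equation}). Put
\[ k_i=\left\lceil\left((1+2t)\lambda_i+t\right)R^2\right\rceil,\qquad \ell=2k_1k_2\cdots k_N. \]

\begin{claim}
For large $R$ there is a polynomial $Q$ on $\R^\ell\times\R^{2N}$, of degree $O(R^2)$, which describes the
support of every $Z\in\mathcal{Y}_R$ on $\Omega_R$ at resolution $e^{-R}$.
\end{claim}

\begin{proof}
Expand $F=\sum_\gamma a_\gamma w^\gamma$, and let $F^*$ be the sum of the terms with $\gamma_i<k_i$ for all $i$.
Let $w\in\Omega_R$. For any other $\gamma$ the set $I=\{i\mid\gamma_i\geq k_i\}$ is nonempty. Apply Cauchy's
inequality with radii $e^t|w_i|$ for $i\in I$ and $|w_i|$ for $i\notin I$. We have $e^t<2$ and
$e^{2t}-1\leq2t(1+2t)$. So
\begin{align*}
 |a_\gamma w^\gamma|&\leq e^{(\Theta(w)+\eta R^2)/2}\prod_{i\in I}e^{-t\gamma_i+t(1+2t)\lambda_iR^2}\\
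 &\leq e^{(\Theta(w)+\eta R^2)/2}\prod_{i\in I}e^{-4\eta R^2-t(\gamma_i-k_i)}.
\end{align*}
Summing over $\gamma$ costs a factor $O(R^{2N})$. Thus $|F-F^*|\leq e^{\Theta/2-3\eta R^2}$ on $\Omega_R$ for
large $R$. At a point of $\Omega_R$ we therefore have
\[ |F^*|^2\leq e^{\Theta-6\eta R^2} \quad\text{or}\quad |F^*|^2\geq\tfrac14\,e^{\Theta-2\eta R^2}, \]
according as the point lies on the support of $Z$ or at distance at least $e^{-R}$ from it.

Let $\tau=\sum_{j\leq M}\Theta^j/j!$, where $M=\lceil2\max_{\Omega_R}\Theta\rceil=O(R^2)$. By Markov's inequality
for the Poisson distribution, $e^\Theta/2\leq\tau\leq e^\Theta$ on $\Omega_R$. So the polynomial
\[ Q(y,w)=\Bigl|\sum_{\gamma_i<k_i\ (\forall i)}y_\gamma w^\gamma\Bigr|^2-e^{-4\eta R^2}\tau(w)
   \quad (y_\gamma\in\C) \]
has the required property, with $y_\gamma=a_\gamma$.
\end{proof}

Fix $K$. Given a small $\varepsilon$, put $R=\log(1/\varepsilon)$ and $E=E(\Omega_R)$. Then
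$|E|=(1+o(1))\,\pi^NR^{2N}$. Let $\mathcal{A}_R$ be the union of the atoms of $\xi_{K,\varepsilon}^E$ which meet
$\mathcal{Y}_R$. By Lemma \ref{lemma: typical equation}, $\mu(\mathcal{A}_R)\to1$. The number of these atoms is
bounded by (\ref{eq: count}). The total number of atoms is at most $(1+1/\varepsilon)^{K^{2N}|E|}$.
So (\ref{eq: two stage}) gives
\[ H_\mu(\xi_{K,\varepsilon}^E)\leq O(R^{2N})+(\ell+1)\left(R+O(\log R)\right)
   +\left(1-\mu(\mathcal{A}_R)\right)K^{2N}|E|\,(R+1). \]
Divide by $|E|\,R$, use (\ref{eq: infimum rule}), and let $\varepsilon\to0$. The resulting bound does not
depend on $K$, so
\[ \idim(\mu)\leq\frac{2}{\pi^N}\prod_{i=1}^N\left((1+2t)\lambda_i+t\right). \]
Let $t\to0$. By (\ref{eq: trace}) and the inequality of arithmetic and geometric means,
\[ \idim(\mu)\leq\frac{2\lambda_1\cdots\lambda_N}{\pi^N}\leq2\left(\frac{v(\mu)}{N}\right)^N. \]
This proves the theorem. \qed

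\section{Example: perturbations of a theta divisor} \label{section: example}

In this section we prove Theorem \ref{theorem: lower bound}. As in \cite{Gromov}, the subvarieties come
from sections of a positive line bundle. We have to keep track of the constant.

Let $q=n+1$ and $\Lambda=\Z[i]^q\subset\C^q$. For an entire function $F$ on $\C^q$ and $b\in\Lambda$ put
\[ \norm{F}=\sup_z|F(z)|e^{-2\pi|z|^2},\qquad (\tau_bF)(z)=F(z+b)\,e^{-4\pi z\cdot\bar b-2\pi|b|^2}. \]
The operators $\tau_b$ form an action of $\Lambda$, and they act on $|F|e^{-2\pi|z|^2}$ by translations.
Let $V_m$ be the space of entire functions fixed by all $\tau_b$ with $b\in m\Lambda$. These are the sections
of a product of line bundles of degree $4m^2$ on the elliptic curve $\C/m\Z[i]$. So
$\dim_\C V_m=(4m^2)^q$, and $V_1$ has no base points. By Bertini's theorem we can choose $F_0\in V_1$ such
that $F_0(0)\neq0$ and $dF_0\neq0$ on the zero set of $F_0$.

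For $\eta>0$ let $\mathcal{F}=\{F_0+U\mid U \text{ entire},\ \norm{U}\leq\eta\}$. This family is compact
under locally uniform convergence and invariant under every $\tau_b$. Fix $\eta$ so small that each
$F\in\mathcal{F}$ satisfies $F(0)\neq0$ and $dF\neq0$ on its zero set $X_F$. This is possible by Cauchy's
estimates on one period cube and the invariance. In the same way, compactness and invariance give
\begin{equation} \label{eq: L1 bound}
  \sup_{F\in\mathcal{F}}\ \sup_{b\in\Lambda}\int_{b+[0,1]^{2q}}\left|\log|F|^2-4\pi|z|^2\right|<\infty.
\end{equation}
By Hurwitz's theorem $F\mapsto X_F$ is continuous.

\begin{lemma} \label{lemma: volume}
For $F\in\mathcal{F}$, $a\in\C^q$ and $t\geq1$,
\[ \vol\left(t^{-1}X_F\cap B(a,1)\right)\leq4q\,b_q\,t^2+Ct. \]
\end{lemma}

\begin{proof}
Take a smooth function $0\leq\chi\leq1$ which equals $1$ on $B(ta,t)$, vanishes outside $B(ta,t+1)$ and
satisfies $|\Delta\chi|\leq C$. The support of $\Delta\chi$ meets at most $Ct^{2q-1}$ period cubes. By the
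Poincar\'e--Lelong formula and (\ref{eq: L1 bound}),
\begin{align*}
 \vol(X_F\cap B(ta,t))&\leq\frac{1}{4\pi}\int\log|F|^2\,\Delta\chi
   \leq\int|z|^2\Delta\chi+Ct^{2q-1}\\
 &=4q\int\chi+Ct^{2q-1}\leq4q\,b_q\,t^{2q}+Ct^{2q-1}.
\end{align*}
Divide by $t^{2q-2}$.
\end{proof}

Fix an integer $L\geq1$. For a multiple $m$ of $L$, let $V_m'$ be the space of $U\in V_m$ which vanish on
$L\Lambda$. Then $\dim_\C V_m'\geq(4^q-L^{-2q})\,m^{2q}$.

\begin{lemma} \label{lemma: separation}
There is $\varepsilon>0$, independent of $m$, with the following property. If $U,U'\in V_m'$ have norm at
most $\eta$ and $\mathbf{d}_{[0,m]^{2q}}(X_{F_0+U},X_{F_0+U'})<\varepsilon$, then $\norm{U-U'}\leq\eta/2$.
\end{lemma}

\begin{proof}
Otherwise we have counterexamples $m_j,U_j,U_j'$ with $\varepsilon_j\to0$. The zero sets are
$m_j\Lambda$-periodic, so they are $\varepsilon_j$-close for $\mathbf{d}_{\C^q}$. After applying some $\tau_b$
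with $b\in L\Lambda$, we can assume that $|U_j-U_j'|e^{-2\pi|z|^2}>\eta/2$ at a point of $[0,L]^{2q}$.
Passing to a subsequence, we obtain two distinct functions $F,F'\in\mathcal{F}$ with $X_F=X_{F'}$ and
$F(0)=F'(0)\neq0$. Both divisors are reduced, so $F'/F$ is entire and has no zeros. The harmonic function
$\log|F'/F|$ is bounded, by (\ref{eq: L1 bound}) and the mean value property. Hence $F'/F$ is constant,
and it equals $1$ at the origin. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: lower bound}]
For large $d$ define $t\geq1$ by $4q\,b_q\,t^2+Ct=d$, with the constant of Lemma \ref{lemma: volume}.
Then $4t^2=(1+o(1))\,d/(q\,b_q)$. Let $W$ be the set of points of $3\Z[i]^{N-q}$ in the cube
$[0,m/t]^{2(N-q)}$. (It is a single point if $q=N$.) We have $|W|\geq(m/3t)^{2(N-q)}$.

Give $(V_m')^W$ the maximum norm, and let $B$ be its closed ball of radius $\eta$. To
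$(U_c)_{c\in W}\in B$ we assign the subvariety
\[ X=\bigcup_{c\in W}\left(t^{-1}X_{F_0+U_c}\right)\times\{c\}\subset\C^q\times\C^{N-q}. \]
A unit ball meets at most one of the planes $\C^q\times\{c\}$. So $X\in\M_d$ by Lemma \ref{lemma: volume},
and we get a continuous map $B\to\M_d$. Moreover
\[ \delta_{X_{F_0+U_c}}(tz)=\min\left(1,\ t\,\delta_X(z,c)\right). \]
So if the images of two points of $B$ are less than $\varepsilon/t$ apart for $\mathbf{d}_{[0,m/t]^{2N}}$, then
the points are at most $\eta/2$ apart, by Lemma \ref{lemma: separation}. By (\ref{eq: widim of ball}),
\[ \widim_{\varepsilon/t}\left(\M_d,\mathbf{d}_{[0,m/t]^{2N}}\right)\geq\dim_\R(V_m')^W
   \geq2\left(4^q-L^{-2q}\right)m^{2q}\left(\frac{m}{3t}\right)^{2(N-q)}. \]
Divide by $(m/t)^{2N}$ and let $m\to\infty$. Then let $L\to\infty$. We obtain
\[ \mdim(\M_d)\geq2\cdot9^{\,q-N}(4t^2)^q, \]
which proves the theorem.
\end{proof}

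\end{document}
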